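\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}\def\D{{\mathbb D}}\def\Id{{\rm Id}}\def\e{\varepsilon}
\def\rk{{\rm rk}}\def\dist{{\rm dist}}\def\NN{{\mathcal N}}\def\OO{{\mathcal O}}
\def\Good{{\mathcal E}_{good}}\def\tM{\widetilde M}

\title{The limiting spectral law for directed percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Keep each of the two orientations of each edge of $\Z^d$, $d\ge2$, independently with probability $p\in(0,1)$. We prove that the eigenvalue distribution of the adjacency matrix of this directed graph in a large box converges to a deterministic limit. The limit is the Brown measure of the adjacency operator on $\Z^d$, for both free and periodic boundary conditions. The main step is a bound on the number of small singular values of the shifted matrix, valid throughout the supercritical phase.
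\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The spectral measure $\mu(B)$ of an $n\times n$ matrix $B$ gives mass $1/n$ to each eigenvalue, counted with multiplicity. For sparse Hermitian matrices, its limit is determined by the local structure of the underlying graph. For non-Hermitian matrices this is false. A directed path and a directed cycle differ by one edge, yet the eigenvalues of the first are all zero and those of the second are spread over the unit circle. One expects randomness to restore locality.

This has been confirmed for many mean-field models. The circular law for i.i.d.\ matrices \cite{Girko,TV} holds for sparse matrices whose mean degree tends to infinity \cite{RT}. At bounded degree, the limit was obtained by Sah, Sahasrabudhe and Sawhney \cite{SSS} for directed Erd\H os--R\'enyi graphs, and by He and Huang \cite{HH} for random regular digraphs. Han and Song \cite{HS} treat general variance profiles. They assume that the largest variance tends to zero and that the entries satisfy a continuity condition which excludes atoms, and they show that their circular law can fail for entries with an atom at zero. The results on band matrices with discrete entries reviewed in \cite{HS} require a growing bandwidth.

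Much less is known for finite-range models on a lattice, which have been studied in physics since the work of Hatano and Nelson \cite{HN}. In dimension one, Goldsheid and Khoruzhenko \cite{GK} found the limit using products of random matrices. In higher dimensions the Brown measure is expected to describe periodic samples, while free boundary conditions may lead to a different distribution, a phenomenon known as the skin effect; see \cite{PIBB}. Spectra of lattices with randomly deleted and randomly directed bonds have been explored numerically and heuristically in \cite{TYL}.

We consider the lattice counterpart of the directed Erd\H os--R\'enyi graph. Let $\Lambda$ be either a box in $\Z^d$ with all side lengths in $\{L,L+1\}$, or the torus $(\Z/L\Z)^d$. Put $n=|\Lambda|$. Every ordered pair $(x,y)$ of neighbors is {\it open} with probability $p$, independently of all other pairs, and $A_\Lambda$ is the $0/1$ matrix of open pairs. Let $p_c$ be the critical probability of ordinary bond percolation on $\Z^d$. For $p<p_c$ the spectrum comes from small strongly connected components. To our knowledge, convergence of $\mu(A_\Lambda)$ was not known for any $d\ge2$ and $p_c<p<1$, under either boundary condition.

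Denote by $\NN_t(B)$ the number of singular values of $B$ not exceeding $e^{-t}$. Our main estimate is the following.

\begin{theor}[Small singular values]\label{th: sv}
Let $d\ge2$ and $p_c<p<1$. There are $C,c>0$ depending only on $d,p$ such that, for $z$ uniform on $\D=\{|z|\le 3d\}$ and independent of $A_\Lambda$,
$$\E\,\NN_t(A_\Lambda-z\,\Id)\le C\,n\,t^{-1-c}\qquad\mbox{for all $\Lambda$ and all }t\ge1.$$
\end{theor}

Let $A_\infty$ be the adjacency operator of the same model on $\ell^2(\Z^d)$, and let $\nu_z$ be the expected spectral measure of $|A_\infty-z\,\Id|$ at the origin. The function $u(z)=\int\log s\,d\nu_z(s)$ is subharmonic, and the probability measure $\mu_{d,p}=\frac1{2\pi}\Delta u$ is the {\it Brown measure} of $A_\infty$ \cite{Brown}.

\begin{theor}\label{th: main}
Let $d\ge2$ and $0<p<1$. As $L\to\infty$, along boxes or along tori, $\mu(A_\Lambda)$ converges weakly in probability to $\mu_{d,p}$.
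\end{theor}

At the single value $p=p_c$, the proof uses the absence of an infinite cluster in critical bond percolation. This is classical for $d=2$ \cite{Grimmett}, was known for $d\ge11$ \cite{FH}, and was established in 2026 in the remaining dimensions. See the preprint \cite[Corollary~1.2]{WY} for a proof and the history. No other value of $p$ relies on this fact.

\section{Overview of the proof}

By Girko's Hermitization \cite{Girko,BC}, it suffices to show that the small singular values of $M=A_\Lambda-z\,\Id$ contribute little to $\log|\det M|$. Averaging the determinant over $z$ gives $\E\,\NN_t(M)\le Cn/t$, an analogue of the log-H\"older bound of Craig and Simon \cite{CS}. This just fails to be integrable in $t$, and it is sharp for the directed path. Theorem~\ref{th: sv} supplies the missing power of $t$.

Fix $t$. By cutting the lattice, we may assume that $n$ is polynomial in $t$. If $\NN_t(M)$ is large, then $|\det M|$ can be increased substantially by a perturbation supported on slightly more than $n/t$ random rows and columns (Lemma~\ref{l: sample}). Restricting the space of almost null vectors to random coordinates, once those vectors are known not to be sparse, is a technique used in \cite[Sections 8--9]{RT}. Our task is to show that no such increase is possible.

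We start with diagonal perturbations at special sites, called {\it anchors}. An anchor carries a small random appendage whose elimination produces a diagonal entry with polynomially small atoms. Hence diagonal perturbations at anchors gain little. In Section~\ref{s: weights} we deduce that there are weights $h_x$ such that the entries of the inverse matrix between anchors are essentially bounded by $e^{h_x-h_y}$. This conjugation is the imaginary gauge transformation of \cite{HN}. The relation between diagonal perturbations and diagonal scalings is familiar from control theory \cite{Doyle}.

The weights cannot vary quickly, since the resolvent has large rank between any two well mixed sets of anchors. We prove this rank bound in Section~\ref{s: graph}, by induction over a bounded number of scales. In Section~\ref{s: null} we show that the coordinate of an almost null vector at a typical site is controlled by its coordinates at nearby anchors. Thus the bound extends from anchors to random sites, with weights that are constant on a few large cells.

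It remains to remove the weights (Section~\ref{s: sv}). The largest attainable value of the log-determinant is a convex function of them. Its expectation is even, because $A_\Lambda$ and $A_\Lambda^\top$ have the same law. A variance estimate then shows that zero weights are almost optimal. This is the step which excludes the skin effect. Theorem~\ref{th: main} is derived in Section~\ref{s: law}.

\section{Preliminaries}

We write $A=A_\Lambda$ and $M=A-z$, omitting the identity matrix. Unless stated otherwise, $z$ is uniform on $\D$ and independent of everything else. Singular values are denoted by $\sigma_i(\cdot)$, the operator and Euclidean norms by $\|\cdot\|$, and the $\ell_\infty$ distance in $\Lambda$ by $\dist$. The submatrix of $B$ with rows $X$ and columns $Y$ is $B[X,Y]$, and $B_X=B[X,X]$. Constants depend only on $d$ and $p$.

\subsection{Parameters and scales}
Until the end of Section~\ref{s: sv}, we assume that $p_c<p<1$ and that $t$ is large. A constant $c_0=c_0(d,p)\in(0,1)$ will be fixed in Subsection~\ref{ss: anchors}. Set
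$$\alpha=\frac{c_0}{20d},\quad \beta=\frac\alpha2,\quad \kappa=\frac{\beta}{10d},\quad a=\frac{\kappa}{100d},$$
$$\e=e^{-t},\quad \tau=t^{-20d},\quad b=\lceil\log^2t\rceil .$$
Except in the last paragraph of Section~\ref{s: sv}, we assume
\begin{equation}\tag{{\bf A}}\label{A}
n\ge t^{1-a/10}\qquad\mbox{and}\qquad L\le t^{1+a}.
\end{equation}
In particular, $n\le t^{2d}$. The notation $x\lesssim y$ means $x\le(\log t)^Cy$. An event is {\it likely} if it fails with probability at most $Ct^{-10}$.

A {\it scale} is a number $r=L2^{-g}\ge2$ with integer $g\ge0$. Bisecting every side of $\Lambda$ as evenly as possible $g$ times, we obtain the {\it $r$-cells}; for this purpose the torus is viewed as a cube. Their sides lie in $\{\lfloor r\rfloor,\lfloor r\rfloor+1\}$. For $s\le r$, an $r$-cell consists of exactly $(r/s)^d$ $s$-cells. Cells are {\it adjacent} if they are neighbors in the cubic grid of cells. Let $\langle r\rangle$ be the largest scale not exceeding $r$, and put
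$$s_0=\langle t^{(1-\alpha)/d}\rangle\ \le\ s_*=\langle t^{(1-\beta-\kappa)/d}\rangle\ \le\ \lambda=\langle t^{1-\beta}\rangle\ \le\ \lambda'=\langle t^{1-7a}\rangle .$$
Each of these is within a factor $2$ of the indicated power of $t$, except that $\lambda$ or $\lambda'$ may instead equal $L$. Finally, let $s_{j+1}=\langle s_j^{1-\alpha}\rangle$, stopping at the first index $J$ with $s_J^d\le t^a$. Then $J\le C$ and $s_J\ge t^{a/(2d)}$.

\subsection{Determinants and subharmonic functions}
For an $n\times n$ matrix $B$, define
$$\Phi(B)=\sum_i\log(\sigma_i(B)+\e)=\max_{\|E\|\le\e}\log|\det(B+E)|.$$
The equality follows from Weyl's inequality and the singular value decomposition. For the same reason,
\begin{equation}\label{eq: detmax}
\max_{\|W\|\le\rho}|\det(\Id+WB)|=\prod_i(1+\rho\,\sigma_i(B)).
\end{equation}
We will also use the {\it growth bound}: dilating a ball centered at $0$ in a complex normed space by $\rho\ge1$ multiplies the maximum modulus of a polynomial of degree $k$ by at most $\rho^k$.

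\begin{lemma}\label{l: Phi}
Changing one entry of $B$ by at most $1$ changes $\Phi(B)$ by at most $2t$. Moreover, $\Phi(UB)$ and $\Phi(BU)$ are at most $\Phi(B)+\sum_i\log^+\sigma_i(U)$.
\end{lemma}
\begin{proof}
Let $\|E\|\le\e$. By the growth bound, the affine function $w\mapsto\det(B+E+we_ie_j^\top)$ is bounded by $e^{1+\Phi(B)}$ for $|w|\le\e/n$. So it is bounded by $(n/\e)e^{1+\Phi(B)}$ for $|w|\le1$. The second claim follows from Horn's inequalities $\prod_{i\le k}\sigma_i(UB)\le\prod_{i\le k}\sigma_i(U)\sigma_i(B)$, since $\log(e^x+\e)$ is convex and increasing.
\end{proof}

\begin{lemma}\label{l: subh}
{\rm(a)} Let $P\neq0$ be a polynomial with integer coefficients of degree at most $k$. Then $\E\log|P(z)|\ge-Ck$, and the maximum of $|P|$ on any disc of radius $\rho\le1$ is at least $\rho^k$.

{\rm(b)} Let $v$ be a finite subharmonic function on $\C$ with $v(w)\le n\log^+|w|+O(1)$. Then
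$$\E\sup_{|\zeta|\le\tau}\big(v(z+\zeta)-v(z)\big)\le Cn\tau,\qquad \sup_{|\zeta|\le\tau}\E|v(z+\zeta)-v(z)|\le Cn\tau .$$
\end{lemma}
\begin{proof}
The leading coefficient of $P$ has modulus at least $1$. Factoring $P$ gives the first claim in (a), and Cauchy's estimate gives the second. In (b), the Riesz measure $\nu$ of $v$ has mass at most $n$, and
$$v(w')-v(w)=\int\log\frac{|w'-x|}{|w-x|}\,d\nu(x)\le\int\frac{|w'-w|}{|w-x|}\,d\nu(x).$$
It remains to use $\sup_x\E|z-x|^{-1}\le C$.
\end{proof}

\subsection{Connectivity}
In a finite graph, let ${\rm Out}(x)$ be the set of sites reachable from $x$ by open paths, and ${\rm In}(y)$ the set of sites from which $y$ is reachable. Exploring either set examines at most one orientation of each edge. Hence it has the law of the corresponding cluster ${\rm Cl}(\cdot)$ of ordinary percolation. Furthermore, for disjoint $S\ni x$ and $T\ni y$,
\begin{equation}\label{eq: two clusters}
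{\mathbb P}\{{\rm Out}(x)=S,\ {\rm In}(y)=T\}={\mathbb P}\{{\rm Cl}(x)=S,\ {\rm Cl}(y)=T\}.
\end{equation}
Indeed, the conditions inside $S$ and inside $T$ have the same probabilities in the two models, and each boundary edge of $S$ or $T$ contributes one factor $1-p$. See \cite{McD,Linusson} for these identities.

We use the following standard fact (\cite[Theorem 3.1]{Pisztora}, \cite{PP}, \cite[Section 7.4]{Grimmett}). In ordinary percolation with $p>p_c$, restricted to a cube of side $4b$, with probability at least $1-Ce^{-cb}$ one cluster joins all pairs of opposite faces and no other cluster has diameter at least $b$.

Call $x$ {\it outgoing} if it reaches a site at distance $b$, and {\it incoming} if it is reachable from such a site.

\begin{lemma}\label{l: conn}
It is likely that for every outgoing $x$ and incoming $y$ there is an open path from $x$ to $y$ of length at most $b^{d+2}(1+\dist(x,y))$.
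\end{lemma}
\begin{proof}
Take a sequence of at most $C(b+\dist(x,y))$ cubes of side $4b$ in $\Lambda$, each a unit shift of the previous one. Choose it so that the first contains the $b$-neighborhood of $x$ in $\Lambda$, and the last contains that of $y$. It suffices to find a path in their union. If there is none, then in this union ${\rm Out}(x)$ and ${\rm In}(y)$ are disjoint and extend to distance $b$ from $x$ and $y$. By \eqref{eq: two clusters}, we may bound the probability of this in ordinary percolation. There it forces the above property to fail in one of the cubes, since otherwise the crossing clusters of consecutive cubes meet. A union bound completes the proof.
\end{proof}

\section{Anchors and the rank of the resolvent}\label{s: graph}

\subsection{Anchors}\label{ss: anchors}
For a site $x$, put $\pi_i=x+ie_1$, $\pi_i'=\pi_i+e_2$, and $\Pi=\{\pi_i,\pi_i':1\le i\le m\}$; here $e_1,e_2$ are lattice vectors. We say that $x$ carries a {\it comb of length $m$} if the following hold.
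\begin{itemize}
\item The edges $\pi_{i-1}\to\pi_i$, $\pi_i\to\pi_{i-1}$ and $\pi_i'\to\pi_i$ are open for $1\le i\le m$.
\item All other edges with an endpoint in $\Pi$ are closed, except for the edges $\pi_i\to\pi_i'$, whose states $\xi=(\xi_1,\dots,\xi_m)$ are arbitrary.
\end{itemize}
Eliminating $\Pi$ from $A-\zeta$ by a Schur complement adds
$$\varphi_\xi(\zeta)=\big((\zeta-A_\Pi)^{-1}\big)_{\pi_1\pi_1}$$
to the entry $(x,x)$ and changes nothing else. We have $\varphi_\xi=\phi_1$, where $\phi_{m+1}=0$ and $1/\phi_i=\zeta-\xi_i/\zeta-\phi_{i+1}$. Since $\phi_i=\zeta^{-1}+O(\zeta^{-2})$ at infinity for $i\le m$, the function $\phi_i$ determines $\xi_i$ and $\phi_{i+1}$. Thus the $2^m$ rational functions $\varphi_\xi$ are distinct.

In every $s_J$-cell, fix at least $c(s_J/b)^d$ disjoint cubes of side $2b+1$, called {\it blocks}. For $1\le m<b/2$, consider the event that the center of a block is outgoing, is incoming, and carries a comb of length $m$. It depends only on the edges of the block, and not on $\xi$.

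This event has probability at least $c^m$. Indeed, by the Harris inequality the first two properties hold with probability at least $c$. Now impose the comb, and open all edges within the connected set of sites at distance exactly $1$ from $\Pi$. This changes $O(m)$ edges and preserves both properties.

Choose $c_*>0$ so that, for $m(s)=\lfloor c_*\log s\rfloor$, we have $c^{m(s)}\ge1/s$ and $2^{m(s)}\le s$. Then choose $c_0\in(0,1)$ with $\max(p,1-p)^{m(s)}\le s^{-c_0}$ for large $s$. A block has {\it type $j$} if the above event holds with $m=m(s_j)$. A block has at most one type.

A given $s_j$-cell contains no block of type $j$ with probability at most $\exp(-cs_j^{d-1}/b^d)$. So it is likely that, for all $j\le J$, every $s_j$-cell contains one. In each $s_j$-cell, select one such block uniformly at random. Their centers form the set $R_j$ of {\it anchors}.

Condition on the selections and on all edges other than the variables $\xi$ of the selected combs. These variables then remain independent Bernoulli($p$). Hence the function $\varphi_\xi$ at an anchor of $R_j$ takes any given value with probability at most $\delta_j=s_j^{-c_0}$. By the choice of scales,
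\begin{equation}\label{eq: delta}
\delta_0\le t^{-10\alpha},\qquad \delta_{j+1}(s_j/s_{j+1})^d\le t^{-c}.
\end{equation}

\subsection{Two ways of estimating the rank}
Let $\rk(X,Y)$ be the rank of $(\zeta-A)^{-1}[X,Y]$ over the field $\Q(\zeta)$. By the nullity theorem for complementary submatrices,
\begin{equation}\label{eq: nullity}
\rk(X,Y)={\rm rank}\,(A-\zeta)[Y^c,X^c]-n+|X|+|Y|.
\end{equation}
Call a family of pairs $(x_i,y_i)$ {\it regular} if the matrix $\big((\zeta-A)^{-1}_{x_iy_{i'}}\big)_{i,i'}$ is non-singular over $\Q(\zeta)$.

\begin{lemma}[Short paths]\label{l: short}
Let $s$ be a scale, and let $\mathcal P$ be a set of pairs $(x,y)$, each joined by an open path from $x$ to $y$ of length at most $\ell=b^{d+3}s$. Suppose that every $s$-cell contains the second element of at most $k$ pairs. Then $\mathcal P$ splits into $\lesssim k$ regular families. In particular, if $\mathcal P\subset X\times Y$ then $|\mathcal P|\lesssim k\,\rk(X,Y)$.
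\end{lemma}
\begin{proof}
By greedy coloring, split $\mathcal P$ into $\lesssim k$ families in which the second elements are more than $2\ell$ apart. In such a family, $\dist(x_i,y_{i'})>\ell$ for $i\ne i'$. The entry $(x,y)$ of $(\zeta-A)^{-1}=\sum_jA^j\zeta^{-j-1}$ vanishes at infinity to order exactly one plus the length of the shortest open path from $x$ to $y$. Therefore the diagonal term of the determinant has strictly smaller order than every other term.
\end{proof}

We identify subsets of $R_j$ with sets of $s_j$-cells. For such a set $X$, let $\partial X$ be the number of adjacent pairs of $s_j$-cells exactly one of which is in $X$.

\begin{lemma}[Extension]\label{l: ext}
The following event is likely. Let $j\le j'\le J$, let $X,Y\subset R_j$ be disjoint, and let $\OO$ be a union of $s_j$-cells. Then $\Omega=(R_{j'}\cap\OO)\setminus(X\cup Y)$ has a partition $X'\sqcup Y'$ with
$$\rk(X\cup X',Y\cup Y')\lesssim \rk(X,Y)+1+\partial X+\partial Y+\partial\OO+\delta_{j'}|\Omega|.$$
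\end{lemma}
\begin{proof}
Condition as above, and fix $X,Y,\OO$. In \eqref{eq: nullity}, eliminate the combs at $\Omega$ and replace their functions $\varphi_\xi$ by independent indeterminates $v_x$. Let $\rho$ be the resulting value of the right-hand side.

Substitute the true values one at a time. A non-zero minor is affine in $v_x$, so at most one value of $v_x$ lowers the rank, and it lowers it by one. Thus $\rho-\rk(X,Y)$ is stochastically dominated by a Binomial$(|\Omega|,\delta_{j'})$ variable.

Return to the indeterminates, and let $x\in\Omega$. We use a standard observation from rank completion (cf.\ \cite{Geelen}). If neither the deletion of row $x$ nor that of column $x$ lowered the rank, there would be left and right null vectors not vanishing at $x$. Changing $v_x$ would then raise the rank, which is impossible for an indeterminate. So $x$ can be added to $Y$ or to $X$ without changing $\rho$. Continue until $\Omega$ is exhausted. The remaining submatrix contains no $v_x$, and hence $\rk(X\cup X',Y\cup Y')=\rho$.

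A set of cells is determined by its boundary up to complementation. So there are at most $t^{Ck}$ triples with $1+\partial X+\partial Y+\partial\OO=k$. The binomial variable exceeds $y\ge6\delta_{j'}|\Omega|$ with probability at most $2^{-y}$. Take $y=6\delta_{j'}|\Omega|+C'k\log t$ and apply the union bound.
\end{proof}

\subsection{Rank between mixed sets}
Suppose that the anchors of $R_j$ in some region are partitioned as $X\sqcup Y$. Color a cell of scale at least $s_j$ in this region by $X$ if at least half of its anchors are in $X$, and by $Y$ otherwise. For a union $B$ of $r$-cells, let $k_B(r)$ be the number of adjacent pairs of $r$-cells in $B$ with different colors.

Recall the isoperimetric inequality in a grid box with sides within a factor $2$ of each other: if a partition into two parts cuts $k$ edges, the smaller part has at most $Ck^{d/(d-1)}$ elements.

\begin{lemma}\label{l: color}
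Let $B$ be an $r$-cell or a union of two adjacent $r$-cells, and let $r_1\in[s_j,r]$ be a scale. Put $w_B=\sum_{s_j\le r'\le r_1}k_B(r')(r'/s_j)^d$, the sum being over scales. Then
$$\min(|X\cap B|,|Y\cap B|)\le Cw_B+C(r_1/s_j)^d\,k_B(r_1)^{d/(d-1)}.$$
The left-hand side is also at most $C(r/r_1)w_B$.
\end{lemma}
\begin{proof}
If a cell and its parent have different colors, then the parent contains two adjacent children with different colors. Hence at most $2^dw_B$ anchors differ in color from their $r_1$-cell. By isoperimetry, at most $Ck_B(r_1)^{d/(d-1)}$ of the $r_1$-cells have the less frequent color. Their number is also at most $(r/r_1)^d$. A weighted geometric mean of these two bounds is $Ck_B(r_1)\,r/r_1$.
\end{proof}

\begin{prop}\label{p: rank}
Put $\ell_j=\min(L,s_j^d/s_J^{d-1})$. Suppose that the events of Lemmas~\ref{l: conn} and~\ref{l: ext} occur. Let $j\le J$, let $r\in[s_j,\ell_j]$ be a scale, let $\OO$ be a union of $r$-cells, and let $R_j\cap\OO=X\sqcup Y$. Then
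$$k_\OO(r)\,(r/s_j)^d\lesssim\rk(X,Y).$$
\end{prop}
\begin{proof}
All anchors are outgoing and incoming, so Lemma~\ref{l: short} applies to anchors in equal or adjacent cells. This proves the case $j=J$, where $r=s_J$. We proceed by downward induction; recall that $J\le C$.

Select $k\ge k_\OO(r)/(4d)$ disjoint pairs of adjacent $r$-cells with different colors, and restrict $\OO,X,Y$ to their union. We may assume that $k\ge1$. Put $N=(r/s_j)^d$, $q=(s_j/s_{j+1})^d$ and $\rho=\rk(X,Y)$.

Each selected pair $B$ contains at least $N/2$ anchors of each color. So it contains at least $cN^{(d-1)/d}$ adjacent pairs of $s_j$-cells with different colors. By Lemma~\ref{l: short}, $k_\OO(s_j)\lesssim\rho$. Since $\partial\OO\le CkN^{(d-1)/d}$, it follows that $1+\partial X+\partial Y+\partial\OO\lesssim\rho$. Lemma~\ref{l: ext} now gives a partition $R_{j+1}\cap\OO=X'\sqcup Y'$ with
\begin{equation}\label{eq: rho'}
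\rho':=\rk(X\cup X',Y\cup Y')\lesssim\rho+\delta_{j+1}q\,kN .
\end{equation}

Let $k'$ be the number of $s_j$-cells containing an anchor of $R_{j+1}$ whose color differs from that of the cell's anchor in $R_j$. By Lemma~\ref{l: short}, $k'\lesssim\rho'$. Apply Lemma~\ref{l: color} to $X',Y'$ with $r_1=\min(r,\ell_{j+1})$, noting that $r/r_1\le q$. Together with the induction hypothesis, it yields
$$q\,(kN/2-k')\le\sum_B\min(|X'\cap B|,|Y'\cap B|)\lesssim q\rho'.$$
Thus $kN\lesssim\rho'$. By \eqref{eq: delta}, the last term of \eqref{eq: rho'} can be absorbed, and $kN\lesssim\rho$.
\end{proof}

\section{Diagonal perturbations and weights}\label{s: weights}

From now on $R=R_0$, so that $|R|\le Cnt^{\alpha-1}$. The letter $D$ denotes a complex diagonal matrix supported on $R$.

\subsection{Perturbations at anchors}
Let $\Phi^*=\max_{\|D\|\le1}\Phi(M+D)$.

\begin{lemma}\label{l: gain}
There is a likely event $\mathcal E$ such that $\E\,{\bf1}_{\mathcal E}(\Phi^*-\Phi(M))\lesssim nt^{-9\alpha}$.
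\end{lemma}
\begin{proof}
There are at most $t$ combs of length $m(s_0)$. So it is likely that $z$ is at distance at least $\tau$ from the eigenvalues of all the matrices $A_\Pi$ and from the zeros of all the differences $\varphi_\xi-\varphi_{\xi'}$, $\xi\ne\xi'$. These differences are ratios of integer polynomials of degree $O(\log t)$. Hence, for some $T\lesssim1$,
$$\|(A_\Pi-z)^{-1}\|\le e^T,\qquad|\varphi_\xi(z)-\varphi_{\xi'}(z)|\ge e^{-T}.$$
Fix such a $z$. Order the anchors, and let $\Phi_i$ be the maximum over those $D$ which are supported on the first $i$ of them. By Lemma~\ref{l: Phi}, $0\le\Phi_i-\Phi_{i-1}\le2t$.

Condition on everything except the variable $\xi$ at the $i$-th anchor $x$. Block elimination gives
$$M+D=U_1\Big(\big((M+D)_{\Pi^c}+\varphi_\xi(z)e_xe_x^\top\big)\oplus\Id_\Pi\Big)U_2.$$
Here $U_1^{\pm1},U_2^{\pm1}$ act non-trivially only on the coordinates $\Pi\cup\{x\}$ and have norms at most $Ce^T$. By Lemma~\ref{l: Phi}, removing $U_1,U_2$ changes $\Phi$ by $\lesssim1$.

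Replace $\varphi_\xi(z)$ in the middle factor by a variable $w$. Let $F(w)$ be the maximum of $e^\Phi$ of this factor over $D$ supported on the first $i-1$ anchors, $\|D\|\le1$. The function $F$ does not depend on $\xi$, and it is a maximum of moduli of affine functions. If $\gamma$ is the largest modulus of their slopes, then
$$|F(w)-F(w')|\le\gamma|w-w'|\le F(w)+F(w').$$
The second inequality shows that $F(\varphi_\xi(z))\ge\gamma e^{-T}/2$ for all $\xi$ but at most one. For these $\xi$, the first inequality gives $\Phi_i-\Phi_{i-1}\lesssim1$. Therefore $\E(\Phi_i-\Phi_{i-1})\lesssim1+\delta_0t$. Sum over $i$ and use \eqref{eq: delta}.
\end{proof}

Put $K_1=t^{1-2\alpha}$ and
$$\Psi(w)=\max_{\|D\|\le1}\big(\Phi(A-w+D)-K_1|{\rm supp}\,D|\big).$$
This is a continuous subharmonic function to which Lemma~\ref{l: subh}(b) applies. Also, it is likely that $z$ is at distance at least $\tau$ from the spectrum of $A$. So it is likely that
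\begin{equation}\label{eq: stable}
\sup_{|\zeta|\le\tau}\Psi(z+\zeta)\le\Psi(z)+1,\qquad|\det M|\ge\tau^n.
\end{equation}
Let $\Good$ be the intersection of all likely events introduced so far. It depends only on $A$, $z$ and the anchors. We write $\E'Y=\E({\bf1}_{\Good}Y)$, and we work on $\Good$ for the rest of this section.

Let $D_0$ attain the maximum in $\Psi(z)$, and let $I$ be its support. Choose $E_0$ with $\|E_0\|\le\e$ so that
$$\tM=M+D_0+E_0\quad\mbox{satisfies}\quad\log|\det\tM|=\Phi(M+D_0).$$
Then $\Phi(M)+K_1|I|\le\log|\det\tM|\le\Phi^*$. By Lemma~\ref{l: gain},
\begin{equation}\label{eq: I}
\E'|I|\lesssim nt^{-1-7\alpha}.
\end{equation}

\subsection{Construction of the weights}

\begin{lemma}\label{l: gauge}
There is a function $h:R\to[0,t]$ such that, for all $|\zeta|\le\tau/(100n)$, the matrix $G=(\tM-\zeta)^{-1}$ satisfies $\|G\|\le100ne^t$ and
$$|G_{xy}|\le e^{2K_1+h_x-h_y},\quad|G_{xi}|\le e^{2K_1+h_x},\quad|G_{iy}|\le e^{2K_1+t-h_y}$$
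for all $x,y\in R$ and $i\in\Lambda$.
\end{lemma}
\begin{proof}
Consider $q=\det(\tM-\zeta+D+E)/\det\tM$ on the domain
$$|\zeta|\le\tau,\qquad\|D\|\le e^{-K_1}/n,\qquad\|E\|\le\e/n.$$
Expand $q$ in the variables $D_x$, $x\in R\setminus I$. By \eqref{eq: stable}, the growth bound and Cauchy's estimate, the coefficient of $\prod_{x\in I'}D_x$ has modulus at most $e^{2+K_1|I'|}$. Summing over $I'$ gives $|q|\le e^3$.

By the Schwarz lemma, $|q-1|\le1/4$ on the domain shrunk by the factor $100$. Put $\varrho=e^{-K_1}/(100n)$. Since $E$ is arbitrary, $G=(\tM-\zeta+D)^{-1}$ has norm at most $100ne^t$ whenever $|\zeta|\le\tau/100$ and $\|D\|\le\varrho$.

For a function $F$ of $(\zeta,D)$, let $[F]$ be the mean of $\log\|F\|$ over the torus $|\zeta|=\tau/100$, $|D_x|=\varrho$ ($x\in R$). Let $G_{x\cdot}$ and $G_{\cdot y}$ denote rows and columns, and define $h_x=[G_{x\cdot}]$. Then $-C\le h_x\le t+\log(100n)$.

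Let $F$ be $G$ or one of its rows. As a function of $w=D_y$, it has the form $(F_0+wF_1)/q(w)$ with $q$ affine. Put $m=\max(\|F_0\|,\varrho\|F_1\|)$. On the circle $|w|=\varrho$ we have $\|\partial_wF\|\le3m/\varrho$. By subharmonicity, the mean of $\log\|F\|$ over this circle is at least $\log(4m/5)$. Hence $[\partial_wF]\le[F]+\log(4/\varrho)$. Since $\partial_wG=-G_{\cdot y}G_{y\cdot}$, we obtain
$$[G_{xy}]+h_y\le h_x+\log(4/\varrho),\qquad[G_{\cdot y}]+h_y\le t+\log(400n/\varrho).$$

Finally, let $g$ be an entry of $G$. Then $gq$ is a polynomial of degree at most $n$ in $\zeta$, and setting $D=0$ does not increase the mean of $\log|gq|$. On a concentric disc $n$ times smaller than a given circle, a polynomial of degree at most $n$ is bounded by $e$ times its geometric mean on that circle, as one sees by factoring it. So $|g(\zeta,0)|\le5e^{[g]}$ for $|\zeta|\le\tau/(100n)$. It remains to truncate $h$ to $[0,t]$. All powers of $n$ are absorbed by $e^{K_1}$.
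\end{proof}

A {\it list} is a finite sequence of pairs $(x,\eta)\in\Lambda\times[0,t]$; we call $\eta$ the weight of the entry. Given a list, let $U$ be the matrix $\Id$ with a column $e^\eta e_x$ appended for each entry. Let $V$ be $\e\,\Id$ with a row $e^{-\eta}e_x^\top$ appended for each entry. Then
\begin{equation}\label{eq: list}
\det(\tM-\zeta+UWV)=\det(\tM-\zeta)\det(\Id+WB),\qquad B=V(\tM-\zeta)^{-1}U.
\end{equation}

\begin{cor}\label{c: key}
Every regular family of pairs $(x_i,y_i)\in R\times R$ satisfies $\sum_i(h_{y_i}-h_{x_i})\lesssim n$.
\end{cor}
\begin{proof}
Take the list $(x,h_x)_{x\in R}$ and $|\zeta|\le\tau/(100n)$. By Lemma~\ref{l: gauge}, $\|B\|\le e^{3K_1}$, and at most $2|R|$ singular values of $B$ exceed $100n$. For $|w_i|\le1$, the matrix
$$M-\zeta+\sum_iw_ie^{h_{y_i}-h_{x_i}}e_{y_i}e_{x_i}^\top$$
has the form $\tM-\zeta+UWV$ with $\|W\|\le2$. Since $|R|K_1\le n$, formulas \eqref{eq: detmax} and \eqref{eq: list} bound its determinant by $e^{Cn\log t}$.

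The coefficient of $\prod_iw_i$ in this determinant is $\pm P(z+\zeta)\exp\sum_i(h_{y_i}-h_{x_i})$. Here $P(w)$ is the minor of $A-w$ obtained by deleting the rows $y_i$ and the columns $x_i$. It has integer coefficients and is non-zero by \eqref{eq: nullity}. By Lemma~\ref{l: subh}(a), we can choose $\zeta$ with $|P(z+\zeta)|\ge e^{-Cn\log t}$. Cauchy's estimate completes the proof.
\end{proof}

\subsection{The weights vary slowly}

\begin{prop}\label{p: slow}
Let $r\ge s_0$ be a scale, and let $1\le K\le t^{1-2a}$. For each $r$-cell $Q$, let $H_Q$ be a median of $h$ on $R\cap Q$. There are numbers $\omega_Q\ge0$, with average $\lesssim t/K^2$ over the $r$-cells, such that the proportion of $x\in R\cap Q$ with $|h_x-H_Q|>3K$ is at most
$$C\omega_Qs_0^d+C(\omega_Q\,r\,t^a)^{d/(d-1)}.$$
\end{prop}
\begin{proof}
By Lemma~\ref{l: short} and Corollary~\ref{c: key}, the sum of $|h_x-h_y|$ over anchors in adjacent $s_0$-cells is $\lesssim n$. So for each integer $i$ we can choose $\vartheta_i\in[iK,(i+\frac12)K]$ with $\partial\{h\le\vartheta_i\}\lesssim n/K$.

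For $0\le i\le t/K$, put $X_i=\{h\le\vartheta_i\}$ and $Y_i=\{h>\vartheta_{i+1}\}$. Corollary~\ref{c: key}, applied to a maximal non-singular submatrix, gives $\rk(X_i,Y_i)\lesssim n/K$. Also $1+\delta_0|R|\lesssim n/K$. By Lemma~\ref{l: ext} with $j=j'=0$ and $\OO=\Lambda$, there is a partition $R=X_i'\sqcup Y_i'$ with
$$X_i'\supset X_i,\qquad Y_i'\supset Y_i,\qquad\rk(X_i',Y_i')\lesssim n/K.$$
Let $w_{i,Q}$ be the quantity of Lemma~\ref{l: color} for this partition, with $B=Q$ and $r_1=\min(r,\ell_0)$. By Proposition~\ref{p: rank}, $\sum_Qw_{i,Q}\lesssim n/K$. Hence $\omega_Q=r^{-d}\sum_iw_{i,Q}$ has the required average.

Suppose that some anchors of $Q$ have $h_x>H_Q+3K$. Take the least $i$ with $\vartheta_i\ge H_Q$. Then $X_i'$ contains at least half of $R\cap Q$, while all these anchors lie in $Y_i'$. So their number is at most $\min(|X_i'\cap Q|,|Y_i'\cap Q|)$. Anchors with $h_x<H_Q-3K$ are treated in the same way, using the largest $i$ with $\vartheta_{i+1}<H_Q$.

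Now divide the bound of Lemma~\ref{l: color} by $(r/s_0)^d$. The first term becomes at most $C\omega_Qs_0^d$. The second vanishes if $r_1=r$. Otherwise $r_1=s_0^d/s_J^{d-1}$, and the second term becomes $C\big(k_Q(r_1)(r_1/r)^{d-1}\big)^{d/(d-1)}$. Here
$$k_Q(r_1)(r_1/r)^{d-1}\le\omega_Q\,r\,s_0^d/r_1\le\omega_Q\,r\,t^a.\qedhere$$
\end{proof}

\section{Almost null vectors are visible on sparse sets}\label{s: null}

For a matrix $T$, put $\Theta(T)=\frac12\log\det(T^*T+\e^2)$. For a row vector $v$, put $|v|_T=\|v(T^*T+\e^2)^{-1/2}\|$. This is the least norm of a vector of coefficients expressing $v$ through the rows of $T$ and of $\e\,\Id$. Appending the row $v$ to $T$ increases $\Theta$ by $\frac12\log(1+|v|_T^2)$. This increment can only decrease when $T$ has more rows.

\subsection{Observation at anchors}
In each $s_*$-cell, choose one element of $R$ uniformly at random, independently of everything else. These sites form the set $O$ of {\it observers}, and $|O|\le Cnt^{\beta+\kappa-1}$.

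For a site $j$ in a $\lambda$-cell $Q$, let $\gamma_j\ge0$ be the least number such that
\begin{equation}\label{eq: repr}
e_j^\top=u^\top M+v^\top+\e g^\top
\end{equation}
for some vectors of norm at most $e^{\gamma_j}$, with $u,g$ supported on $Q$ and $v$ on $O\cap Q$, and such that a representation of the same kind exists for $M^\top$. Clearly $\gamma_j\le t$.

\begin{lemma}\label{l: observe}
$\E'\sum_j\gamma_j\lesssim nt^{1-\kappa}$.
\end{lemma}
\begin{proof}
We treat $M$; for $M^\top$, reverse all paths. Let $Q^\circ$ be the set of sites of $Q$ with no neighbor in $\Lambda\setminus Q$, so that $|Q\setminus Q^\circ|\le Ct^{\beta-1}|Q|$. Let $T$ be the matrix with columns indexed by $Q$ whose rows are $M_{i\cdot}$, $i\in Q^\circ$, and $e_x^\top$, $x\in O\cap Q$. For $S\subset Q^\circ$, let $T^S$ be $T$ without the rows $M_{i\cdot}$, $i\in S$. Put $\chi_i=\Theta(T)-\Theta(T^{\{i\}})\ge0$.

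{\it Step 1: most rows are almost redundant.} Let $x(i)$ be the observer in the $s_*$-cell of $i$. Call $i\in Q^\circ$ {\it served} if there is an open path from $x(i)$ to $i$ of length at most $b^{d+3}s_*$. By Lemma~\ref{l: short}, the served sites split into $\lesssim s_*^d$ sets $S$, not depending on $z$, such that each family $(x(i),i)_{i\in S}$ is regular.

Regularity means that $A-\zeta$ stays non-singular when its rows $i\in S$ are replaced by $e_{x(i)}^\top$. Hence some minor of $T^S$ of order $|Q^\circ|$ is a non-zero integer polynomial $P(z)$. By the Cauchy--Binet formula, $\Theta(T^S)\ge\log|P(z)|-t|Q\setminus Q^\circ|$. Moreover, $\Theta(T)\le C|Q|$ and $\sum_{i\in S}\chi_i\le\Theta(T)-\Theta(T^S)$. Lemma~\ref{l: subh}(a) now gives
\begin{equation}\label{eq: chi}
\E\sum_{i\ {\rm served}}\chi_i\lesssim s_*^d\,t^\beta|Q|\le t^{1-\kappa}|Q|.
\end{equation}
This expectation is taken over the whole event on which $R$ is defined.

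{\it Step 2: flipping an edge.} Let $i$ be served, and let $j$ be a neighbor of $i$ such that the edge $(i,j)$ lies in none of the blocks centered at $R$. Let $\chi_i^j$ be the value of $\chi_i$ after the state of this edge is flipped. The flip changes neither $T^{\{i\}}$ nor the fact that $i$ is served. The two versions of row $i$ differ by $\pm e_j^\top$, so
$$|e_j^\top|_T\le e^{\chi_i}+e^{\chi_i^j}.$$
The flip also changes the joint probability of $(A,R,O)$ by at most a constant factor. Indeed, it changes the number of blocks of type $0$ in at most one $s_0$-cell, by at most one, and it does not affect the selected blocks. Hence \eqref{eq: chi} also holds for the sum of $\chi_i^j$ over all such $(i,j)$.

{\it Step 3: all sites.} We work on $\Good$. Call $j$ {\it fed} if it is reachable from a site at distance $b+1$. Such a site has an incoming neighbor $i$, which is served provided that $i\in Q^\circ$. By Step 2, the expected sum of $\gamma_j$ over the fed sites at distance more than $2b$ from $R$ and from the other $\lambda$-cells is $\lesssim nt^{1-\kappa}$.

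Suppose that $j$ is not fed, and is at distance more than $5b$ from $R$ and from the other $\lambda$-cells. Let $F$ be the set of sites reachable from $j$ by paths containing no fed site. Then $F$ lies within distance $b$ of $j$, and every open edge leaving $F$ ends at a fed site. We have
$$e_j^\top=\sum_{i\in F}(A_F-z)^{-1}_{ji}\Big(M_{i\cdot}-\sum_{j'\notin F}A_{ij'}e_{j'}^\top\Big).$$
So $\gamma_j\le\log^+\|(A_F-z)^{-1}\|+C\log t+\sum\gamma_{j'}$, where the sum is over the fed sites within distance $b+1$ of $j$. By Lemma~\ref{l: subh}(a), the first term has mean at most $C|F|\lesssim1$.

The number of sites not yet covered is $\lesssim nt^{\beta-1}+|R|$. For these we use $\gamma_j\le t$.
\end{proof}

\subsection{Observation at random sites}
Let $k=\lceil nt^{a-1}\rceil\le2nt^{a-1}$. Let $y_1,\dots,y_k$ be uniform random sites, independent of each other and of everything else, and let $S$ be the matrix with rows $e_{y_i}^\top$.

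\begin{lemma}\label{l: sample}
Let $n_1$ and $n_2$ be the numbers of singular values below $2e^{-t/10}$ of the matrices $\binom MS$ and $\binom{M^\top}S$. Then $\E(n_1+n_2)\lesssim nt^{-1-a}$.
\end{lemma}
\begin{proof}
It suffices to consider $T=\binom MS$. Put $g_j(z)=\frac12\log(1+|e_j^\top|_T^2)$. When the rows of $S$ are appended one at a time, the expected increments of $\Theta$ decrease. Their sum is at most $Cn$, since $\Theta(T)\le Cn$ and $\E\,\Theta(M)\ge\E\log|\det M|\ge-Cn$. Therefore $\E\sum_jg_j(z)\le Cn^2/k\le Cnt^{1-a}$.

Let $z'=z+\zeta$, where $\zeta$ is independent and uniform on the disc of radius $\tau$. Put $F=\{j:g_j(z')>t/100\}$. Each $g_j$ is a difference of two subharmonic functions. By Lemma~\ref{l: subh}(b), it is likely that $|g_j(z)-g_j(z')|\le1$ for all $j$. The expectation of $|F|$ on this event is at most $Cnt^{-a}$.

The set $F$ is determined by $A,S,z'$, and the joint density of $(z,z')$ is at most $C\tau^{-2}$ on a bounded set. So, with probability at least $1-Cn\tau^2$, the point $z$ is at distance at least $\tau^2$ from the spectrum of $A_F$. In that case $|\det(A_F-z)|\ge\tau^{2|F|}$.

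Assume that both events occur, and let $v$ be a unit vector with $\|Tv\|\le2e^{-t/10}$. For $j\notin F$,
$$|v_j|\le e^{g_j(z)}(\|Tv\|+\e)\le Ce^{-0.09t}.$$
It follows that $v_F\ne0$ and $\|(A_F-z)v_F\|\le e^{-t/20}\|v_F\|$. This holds on a subspace of dimension $n_1$, so $|\det(A_F-z)|\le C^{|F|}e^{-n_1t/20}$. Hence $n_1\lesssim|F|/t$.
\end{proof}

\section{The small singular values}\label{s: sv}

Let $k'=\lceil nt^{\kappa/2-1}\rceil$. Let $\mathfrak e_1,\mathfrak e_2,\dots$ be uniform random undirected edges of $\Lambda$, and let $l$ be uniform on $\{0,\dots,k'-1\}$. All these choices are independent of each other and of the preceding ones.

Let $q\le(2t^{8a})^d$ be the number of $\lambda'$-cells. For $\eta\in\R^q$, let $\Gamma_\eta$ be the $k\times k$ diagonal matrix whose $i$-th entry is $e^{\eta_Q}$, where $Q$ is the $\lambda'$-cell of $y_i$. Define
$$f_l(\eta)=\max_{A',\ \|W\|\le1}\Phi\big(A'-z+S^\top\Gamma_\eta W\Gamma_\eta^{-1}S\big).$$
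Here $A'$ ranges over the configurations which agree with $A$ except on the two orientations of $\mathfrak e_1,\dots,\mathfrak e_l$. The maximization over $A'$ serves to reduce the variance, which is needed when $d=2$. Write $f=f_l$ and $f_{\min}=\min_{[0,t]^q}f$. Then $\Phi(M)\le f_{\min}\le f(0)$.

\subsection{An upper bound with weights}

\begin{prop}\label{p: upper}
$\E'(f_{\min}-\Phi(M))\lesssim nt^{-a}$.
\end{prop}
\begin{proof}
For a matrix $B$, put $\Xi(B)=\frac12\log\det(\Id+n^4B^*B)$. Multiplying a row by $e^s$ changes $\Xi$ by at most $|s|$. Appending a row of the form $v_1^\top B+v_2^\top$ increases $\Xi$ by at most $\log(1+\|v_1\|+n^2\|v_2\|)$. The same holds for columns. We construct a list in four steps, keeping track of $\Xi(B)$ for $B=VGU$ and $G=\tM^{-1}$.

{\it Step 1.} Start with the list $(x,h_x)_{x\in O\cup I}$. Since $|\det\tM|\ge\tau^n$, the matrix $\tM$ has $\lesssim n/t$ singular values below $e^{-t/2}$. As $\|\e G\|\le100n$, we get $\Xi(\e G)\lesssim1+n/t$. By Lemma~\ref{l: gauge}, each further row or column adds at most $3K_1$. So $\Xi(B)\lesssim nt^{-\alpha}$.

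{\it Step 2.} Apply Proposition~\ref{p: slow} with $r=\lambda$ and $K=t^{1-\kappa}$. Call a $\lambda$-cell {\it good} if $\omega_Q\le t^{3\kappa-1}$. The proportion of the other cells is $\lesssim t^{-\kappa}$. In a good cell, the proportion of anchors with $|h_x-H_Q|>3K$ is at most
$$Ct^{3\kappa-\alpha}+Ct^{-(\beta-4\kappa)d/(d-1)}\le Ct^{-\beta-2\kappa}.$$
Whenever such an anchor is in the list, reset its weight to $H_Q$. Each reset costs at most $2t$. The observers were chosen independently of $h$. Using \eqref{eq: I}, we see that the expected total cost is $\lesssim t\,(|O|t^{-\beta-2\kappa}+\E'|I|)\lesssim nt^{-\kappa}$.

{\it Step 3.} Let $j$ run through $y_1,\dots,y_k$ and the endpoints of $\mathfrak e_1,\dots,\mathfrak e_l$. Append $(j,\eta)$ with $\eta=H_Q$, where $Q$ is the $\lambda$-cell of $j$. Since $MG=\Id-(D_0+E_0)G$, formula \eqref{eq: repr} shows that the new row of $B$ is
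$$e^{-\eta}e_j^\top GU=e^{-\eta}u^\top U+e^{-\eta}(v-D_0u)^\top GU+e^{-\eta}(g-\e^{-1}E_0^\top u)^\top\e GU.$$
Put $K_Q=3K$ if $Q$ is good, and $K_Q=t$ otherwise. All entries of the list located in $Q$ have weights within $K_Q$ of $\eta$. Since $u$ is supported on $Q$ and $\eta\ge0$, the first term has norm at most $ne^{\gamma_j+K_Q}$. The vector $v-D_0u$ is supported on $(O\cup I)\cap Q$. So the other two terms are combinations of existing rows, with coefficients of norm at most $Ce^{\gamma_j+K_Q}$.

Thus the new row costs at most $\gamma_j+K_Q+C\log t$. The new column $e^\eta VGe_j$ is treated in the same way, using the representation for $M^\top$ and the inequality $\e e^\eta\le1$. Each of the at most $3k'$ appended sites is independent of $\gamma$ and $h$, and takes any given value with probability at most $C/n$. By Lemma~\ref{l: observe}, the expected total cost is $\lesssim k't^{1-\kappa}\lesssim nt^{-\kappa/2}$.

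{\it Step 4.} If an edge $\mathfrak e_i$ joins two $\lambda$-cells, make the weights of its two endpoints equal. The expected cost is at most $Ck't^\beta\le nt^{-\kappa}$.

Next, apply Proposition~\ref{p: slow} with $r=\lambda'$ and $K=t^{1-2a}$, and let $H'\in[0,t]^q$ be the vector of medians. A proportion is at most one, so the bound of the proposition may be replaced by $C\omega_Q(s_0^d+\lambda't^a)$. The average of this over the cells is $\lesssim t^{-2a}$. Therefore the average over $x\in R$ of $|h_x-H'_{Q'}|$, where $Q'$ is the $\lambda'$-cell of $x$, is $\lesssim t^{1-2a}$.

For a $\lambda$-cell $Q\subset Q'$, the definition of a median shows that $|H_Q-H'_{Q'}|$ is at most twice the average of $|h_x-H'_{Q'}|$ over $R\cap Q$. Change the weight of each $y_i$ from $H_Q$ to $H'_{Q'}$. The expected cost is $\lesssim kt^{1-2a}\lesssim nt^{-a}$.

For the final list, we have shown that $\E'\,\Xi(B)\lesssim nt^{-a}$. Consider a matrix $A'-z+E+S^\top\Gamma_{H'}W\Gamma_{H'}^{-1}S$ with $\|E\|\le\e$, as in the definition of $f(H')$. It equals $\tM+UW'V$ for a block diagonal matrix $W'$. The blocks are $(E-E_0)/\e$, the restriction of $-D_0$ to $O\cup I$, the matrix $W$, and a $2\times2$ block of norm at most $1$ for each $\mathfrak e_i$. So $\|W'\|\le2$. By \eqref{eq: detmax} and \eqref{eq: list},
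$$f(H')\le\log|\det\tM|+\sum_i\log(1+2\sigma_i(B))\le\Phi^*+\Xi(B)+1.$$
Here we used that $(1+2s)^2\le(1+4n^{-4})(1+n^4s^2)$ and that $B$ has rank $n$. Lemma~\ref{l: gain} completes the proof.
\end{proof}

\subsection{Removing the weights}

\begin{prop}\label{p: sym}
$\E(f(0)-f_{\min})\le Cnt^{-a}$.
\end{prop}
\begin{proof}
If $q=1$ then $f$ is constant. So assume that $q>1$. Then $\sqrt n\ge L\ge t^{1-7a}$.

The definition of $f$ makes sense for $\eta\in\C^q$ and gives a continuous plurisubharmonic function. It depends only on the real part of $\eta$, because conjugation by a unitary matrix preserves the ball $\|W\|\le1$. Hence $f$ is convex on $\R^q$. The determinant has degree at most $k$ in $W$, so the growth bound gives
\begin{equation}\label{eq: lip}
|f(\eta)-f(\eta')|\le2k\|\eta-\eta'\|_\infty .
\end{equation}
Let $\E_A$ and ${\rm Var}_A$ refer to the randomness of $A$ alone. Transposing $A$ turns $f(\eta)$ into $f(-\eta)$, and therefore $\E_Af(\eta)=\E_Af(-\eta)$.

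Put $\varrho=t^{1-2a}$, and fix $\eta\in[-\varrho,\varrho]^q$. Resampling both orientations of an edge $\mathfrak e$ increases $f_l(\eta)$ by at most $4t$. The increase is also at most the value of $f_{l+1}(\eta)-f_l(\eta)$ when $\mathfrak e_{l+1}=\mathfrak e$. By the Efron--Stein inequality,
$$\E\,{\rm Var}_Af(\eta)\le4t\cdot dn\cdot\E\big(f_{l+1}(\eta)-f_l(\eta)\big)=\frac{4dtn}{k'}\,\E\big(f_{k'}(\eta)-f_0(\eta)\big).$$
We have $\E f_0(\eta)\ge\E\log|\det M|\ge-Cn$. The matrices in the definition of $f_{k'}(0)$ have nuclear norm at most $Cn$, so $f_{k'}(0)\le Cn$. By \eqref{eq: lip}, also $f_{k'}(\eta)\le Cn$. Thus
$$\E\,{\rm Var}_Af(\eta)\le Cnt^{2-\kappa/2}.$$

Let $\bar f(\eta)$ be the average of $f$ over $\eta+[-\varrho,\varrho]^q$. This function is convex and differentiable, and $\bar f(0)\ge f(0)$. The derivative $\partial_i\bar f(0)$ is the average of $(f(\eta)-f(-\eta))/(2\varrho)$ over the face $\eta_i=\varrho$ of the cube. Since $\E_Af$ is even, $\E|\partial_i\bar f(0)|\le C\sqrt n\,t^{2a-\kappa/4}$. By \eqref{eq: lip} and convexity, for $\eta\in[0,t]^q$,
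$$f(\eta)\ge\bar f(\eta)-2k\varrho\ge f(0)-t\sum_i|\partial_i\bar f(0)|-2k\varrho .$$
We have $k\varrho\le2nt^{-a}$. The sum, multiplied by $t$, has expectation at most
$$Cq\sqrt n\,t^{1+2a-\kappa/4}\le Cnt^{8da+9a-\kappa/4}\le Cnt^{-a},$$
since $\kappa/4=25da$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: sv}]
Since $\NN_t\le n$, we may take $t$ large. First assume \eqref{A}. Choose $E_1$ with $\|E_1\|\le\e$ so that $M_1=M+E_1$ has singular values $\sigma_i(M)+\e$. With $n_1,n_2$ as in Lemma~\ref{l: sample}, truncated pseudoinverses give
$$\Id=B_1S+B_1'M_1+P_1=S^\top B_2+M_1B_2'+P_2,$$
where $\|B_i\|,\|B_i'\|\le e^{t/10}$ and ${\rm rank}\,P_i\le n_i$. Consequently, up to a matrix of rank at most $n_1+n_2$,
$$M_1^{-1}=B_1\,(SM_1^{-1}S^\top)\,B_2+B_1SB_2'+B_1'.$$
The matrix $M_1^{-1}$ has $\NN_t(M)$ singular values which are at least $e^t/2$. So $SM_1^{-1}S^\top$ has at least $\NN_t(M)-n_1-n_2$ singular values above $e^{t/2}$. By \eqref{eq: detmax},
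$$f(0)\ge\max_{\|W\|\le1}\log|\det(M_1+S^\top WS)|\ge\Phi(M)+\frac t2\big(\NN_t(M)-n_1-n_2\big).$$
Combine this with Lemma~\ref{l: sample} and Propositions~\ref{p: upper} and~\ref{p: sym}, and use $\NN_t\le n$ outside $\Good$. We get $\E\,\NN_t(M)\lesssim nt^{-1-a}$. This proves the theorem under \eqref{A}, with $c=a/2$.

If $L>t^{1+a}$, delete all edges between different $\langle t^{1+a}\rangle$-cells. This is a perturbation of rank at most $Cnt^{-1-a}$, so it changes $\NN_t$ by at most that amount, and each cell satisfies \eqref{A}. If $n<t^{1-a/10}$, then $\NN_t(M)>0$ implies $|\det M|\le C^ne^{-t}$. In that case $z$ is within $Ce^{-t/n}$ of an eigenvalue of $A$, which has probability at most $Ct\exp(-t^{a/10})$.
\end{proof}

\section{Proof of the limiting law}\label{s: law}

\subsection{Uniform integrability of the logarithm}
Let $p\in(0,1)$ be arbitrary. For $T\ge1$, put
$$Y_T=\frac1n\sum_i\Big(\log\frac1{\sigma_i(M)}-T\Big)_+=\frac1n\int_T^\infty\NN_t(M)\,dt.$$

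\begin{prop}\label{p: ui}
$\lim_{T\to\infty}\limsup_{L\to\infty}\E\,Y_T=0$.
\end{prop}
\begin{proof}
For $p>p_c$, Theorem~\ref{th: sv} gives $\E\,Y_T\le CT^{-c}$.

Let $p\le p_c$, so that the clusters of ordinary percolation on $\Z^d$ are almost surely finite. Fix $k$, and put $F=\{x:|{\rm Out}(x)|\le k\}$. For large $L$ we have $\E|F^c|\le\epsilon_kn$, where $\epsilon_k={\mathbb P}\{|{\rm Cl}(0)|>k\}$ tends to $0$.

No open edge leaves $F$, so $M$ is block triangular. Row $x$ of $M_F^{-1}$ is supported within distance $k$ of $x$, and it coincides with a row of $M_{{\rm Out}(x)}^{-1}$. Up to relabeling, there are finitely many possibilities for $A_{{\rm Out}(x)}$. It follows that
$$M^{-1}=(\Id\oplus M_{F^c}^{-1})\,B,\qquad\|B\|\le C_k(z),$$
where $C_k(z)\ge1$ is non-random, does not depend on $L$, and is finite outside a finite set.

If $C_k(z)\le e^T$, then
$$nY_T\le\sum_i\log^+\frac1{\sigma_i(M_{F^c})}\le C|F^c|-\log|\det M_{F^c}|.$$
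The right-hand side is non-negative, and by Lemma~\ref{l: subh}(a) its mean is at most $C\epsilon_kn$. The area of $\{z\in\D:C_k(z)>e^T\}$ tends to $0$ as $T\to\infty$. The contribution of this set to $\E\,Y_T$ therefore tends to $0$ uniformly in $L$, because $Y_T\le C-\frac1n\log|\det M|$ is bounded in $L^2$. It remains to let $k\to\infty$.
\end{proof}

\subsection{Completion of the proof}
For fixed $z$ and $k$, the diagonal entries of $(M^*M)^k$ are bounded local functions of the configuration. By the law of large numbers, the singular value distribution of $M$ converges weakly in probability to $\nu_z$. By bounded convergence,
$$\frac1n\log|\det M|+Y_T=\frac1n\sum_i\log\max(\sigma_i(M),e^{-T})\longrightarrow u_T(z)$$
in $L^1$ with respect to both $A$ and $z$, where $u_T(z)=\int\log\max(s,e^{-T})\,d\nu_z(s)$. As $T\to\infty$, the functions $u_T$ decrease to the locally integrable function $u$. Proposition~\ref{p: ui} therefore gives
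$$\E\int_\D\Big|\frac1n\log|\det(A-z)|-u(z)\Big|\,d^2z\longrightarrow0.$$
Integrating against $\frac1{2\pi}\Delta\psi$, for a smooth function $\psi$ supported inside $\D$, we obtain $\int\psi\,d\mu(A)\to\int\psi\,d\mu_{d,p}$ in probability. All these measures are supported in $\{|z|\le2d\}$, so Theorem~\ref{th: main} follows.\qed

\end{document}
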